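\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{a4}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theointro}[subsection]{Theorem}
\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{cor}[subsubsection]{Corollary}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\theoremstyle{definition}
\newtheorem{exm}[subsubsection]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\qp}{{\Q_p}}
\newcommand{\qb}{{\overline{\Q}}}
\newcommand{\qpb}{{\overline{\Q}_p}}
\newcommand{\fpb}{{\overline{\mathbb{F}}_p}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\uu}{\mathfrak{u}}
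\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Hun}{\mathrm{H}_1}
\newcommand{\adm}{\mathrm{adm}}

\title{Hodge classes, $p$-adic Galois representations\\
and bad reduction of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be an abelian variety over a finite extension of $\qp$. Its
$p$-adic Galois representation is usually much too small to determine its
Mumford-Tate group. We show that the missing information is the rational
structure given by algebraic cycles in characteristic $p$: a tensor on the
Tate module is a Hodge class if and only if it is fixed by an open subgroup
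of the Galois group and is algebraic on the special fibre. No hypothesis is
made on $p$, on the reduction, on the Newton polygon or on the Mumford-Tate
group. This reduces the semi-stable $p$-adic variational Hodge conjecture
for abelian varieties to the Hodge conjecture. It also gives a short proof
of Morita's conjecture, and turns the Mumford-Tate conjecture into a
rationality statement at one arbitrary place.
\end{abstract}

\section*{Introduction}
Fix a prime $p$, a finite extension $K\subset\qpb$ of $\qp$ and a field
isomorphism $\iota\colon\qpb\to\C$. Let $A$ be an abelian variety over $K$.
We write $\Hun(A,\Q)$ for the singular homology of the complex variety
deduced from $\iota$, and $V_p(A)=\Hun(A,\Q)\otimes\qp$ for the rational
Tate module. If $V$ is any realization of $A$, we put
$$V^{[n]}=V^{\otimes 2n}(-n)\qquad(n\geq0).$$

A \emph{Hodge class} of $A$ is an element of type $(0,0)$ in some
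$\Hun(A,\Q)^{[n]}$. We regard it as an element of $V_p(A)^{[n]}$. The
\emph{Mumford-Tate group} $\MT(A)$ is the subgroup of
$\GL(\Hun(A,\Q))\times\G_m$ fixing all Hodge classes, the second factor
acting on the Tate twist. A \emph{local Tate class} is an element of some
$V_p(A)^{[n]}$ fixed by an open subgroup of $\Gal(\qpb/K)$. By Deligne
\cite{De2}, Hodge classes are independent of $\iota$ and are local Tate
classes. Over a number field, the Mumford-Tate conjecture predicts that Tate
classes are spanned by Hodge classes. Over $K$ this is false, already for
endomorphisms. Our aim is to say which local Tate classes are Hodge classes.

The answer involves the reduction of $A$. After a finite extension of $K$,
we have Raynaud's uniformization $A=G/Y$, where $Y$ is a constant lattice and
$G$ is an extension of an abelian variety $B$ with good reduction by a split
torus $T$. Let $B_0/\fpb$ be the special fibre of $B$. The Tate module has a
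weight filtration $W$ with
$$\Gr^WV_p(A)=(Y\otimes\qp)\oplus V_p(B)\oplus(X_*(T)\otimes\qp(1)),$$
in weights $0,-1,-2$. A local Tate class $s$ lies in $W_0$ (Lemma
\ref{split}), and its image $\bar s$ in $\Gr^W_0$ will be called its
\emph{leading term}. Using bases of the lattices $Y$ and $X_*(T)$, we can
write $\bar s$ as a finite family of local Tate classes
$s_j\in V_p(B)^{[m_j]}$. The crystalline comparison theorem and a
polarization send $s_j$ to the crystalline cohomology of $B_0^{2m_j}$. We say
that $s$ is \emph{algebraic on the special fibre} if each $s_j$ is sent to
the class of an algebraic cycle with coefficients in $\Q$. For $m_j=0$ this
means $s_j\in\Q$.

\begin{theointro}
\label{main}
Let $A$ be an abelian variety over a finite extension of $\qp$. An element of
$V_p(A)^{[n]}$ is a Hodge class if and only if it is a local Tate class and
is algebraic on the special fibre.
\end{theointro}

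In Fontaine's language, the Hodge classes are thus the algebraic tensors on
the filtered $(\Phi,N)$-module of $A$ which are killed by $N$ and lie in
$\Fil^0$.

For a variety with good reduction, Fontaine and Messing conjectured that an
algebraic class of the special fibre which lies in $\Fil^0$ is algebraic on
the generic fibre (see \cite{BEK}). For divisors this is due to Berthelot and
Ogus \cite{BO}, and to Yamashita \cite{Ya} in the semi-stable case. For
ordinary abelian varieties, Hodge loci were described in Serre-Tate
coordinates by Noot \cite{No}. For totally degenerate reduction, Raskind
\cite{Ras} conjectured that all local Tate classes are spanned by cycles.
Gregory and Liedtke \cite{GrL} disproved this for divisors on abelian
varieties, and showed that the obstruction is one of rationality. Theorem
\ref{main} shows that rationality is the only obstruction to being a Hodge
class, in every degree and for every type of reduction.

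The relation between bad reduction and the Mumford-Tate group is the subject
of Morita's conjecture. It was studied by Paugam \cite{Pa} and Vasiu
\cite{Va}, and proved by Lee \cite{Le} and by Madapusi Pera \cite{MP}. Our
starting point is Paugam's observation that the $p$-adic monodromy is a
morphism $V_p(A)(1)\to V_p(A)$ whose exponential lies in the algebraic
envelope of the Galois group.

We now describe the proof. In a first part, we show that being a Hodge class
propagates along connected rigid analytic families.

In a second part, we integrate the $p$-adic monodromy to a family of abelian
varieties through $A$, defined by power series which converge both
$p$-adically and over $\C$. Together with Kummer theory, this shows that a
local Tate class is a Hodge class exactly when its leading term is one. This
already proves Theorem \ref{main} for totally degenerate reduction.

In a third part, we treat the variety $B$. We follow Kisin's method \cite{Ki}
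of lifting the special fibre with its tensors to a variety with complex
multiplication. Such a lift need not exist, but we construct one after
tensoring with a totally real field. We then join it to $B$ inside a $p$-adic
period domain, using a theorem of Gleason and Louren\c{c}o. This part relies
on two 2026 preprints of OpenAI \cite{OA1}, \cite{OA2}; what we use from them
is stated in Theorem \ref{inputs}. The first two parts do not depend on them.

In a fourth part, we give applications and examples. We do not prove the
Mumford-Tate conjecture over number fields. We only show, in Corollary
\ref{global}, that it is equivalent to a rationality property at one place,
which may be chosen freely.

\section{Hodge classes in $p$-adic families}
Let $\bA$ be the moduli space over $\Q$ of principally polarized abelian
varieties of a given dimension with a level $n_0$ structure, where
$n_0\geq3$ is prime to $p$. Let $\cH$ be the de Rham homology of the
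universal family, with its connection and its Hodge filtration.

\subsection{The locus of Hodge classes}
\label{locus}
We recall three known facts.

By \cite{De2}, the Hodge classes of an abelian variety over an algebraically
closed field of characteristic $0$ are defined without reference to a complex
embedding. They have a de Rham and a $p$-adic component, and do not change
under extension of the algebraically closed base field.

Over a finite extension of $\qp$, the de Rham comparison isomorphism sends
the $p$-adic component of a Hodge class to its de Rham component (Blasius and
Wintenberger; see \cite{Bl} and \cite{Mo}, 5.6). So a local Tate class is a
Hodge class if and only if its de Rham image is one.

Finally, let $\mathbf{T}\to\bA$ be the total space of a finite sum of bundles
$\cH^{[n]}$. Each connected component $\Sigma_0$ of the locus of Hodge
classes is a closed algebraic subvariety of $\mathbf{T}_\C$, finite over
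$\bA_\C$ \cite{CDK}. By the first fact it is defined over $\qb$ (see
\cite{CS}). We call the union $\Sigma\subset\mathbf{T}$ of its conjugates a
\emph{Hodge component}. Every geometric point of $\Sigma$ is a Hodge class.

\subsection{Analytic continuation}
Arguments of the following kind are used for divisors in \cite{MaP}.

\begin{prop}
\label{contdR}
Let $\cY$ be a connected smooth rigid space over $K$ or over $\C_p$, and let
$f\colon\cY\to\bA^{an}$ be a morphism. Let $s$ be a horizontal section of a
finite sum of bundles $f^*\cH^{[n]}$ which lies in $\Fil^0$. If $s$ is a
Hodge class at one classical point, then $(f,s)$ factors through a Hodge
component. In particular $s$ is a Hodge class at every classical point.
\end{prop}
\begin{proof}
Let $y$ be the given point, viewed as a $\C_p$-point, and let $x=f(y)$.
Choose a field isomorphism $\C_p\cong\C$, and let $\Sigma$ be the Hodge
component of $(x,s(y))$. Let $\tilde s$ be the horizontal extension of $s(y)$
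to a complex neighbourhood of $x$, and let $Z$ be the analytic germ defined
by the condition $\tilde s\in\Fil^0$. The section $\tilde s$ is rational, so
it sends the points of $Z$ into $\Sigma$. By the analytic Nullstellensatz,
the ideal of $\Sigma$ pulls back to a nilpotent ideal of $\OO_{Z,x}$, and
hence of its completion.

The formal germ of $Z$ and the formal section $\tilde s$ are defined by the
algebraic connection and filtration. The last assertion is therefore true
over $\C_p$. The formal germ of $\cY$ at $y$ is reduced, it maps to the
formal germ of $Z$, and $s=f^*\tilde s$ on it. So the closed analytic
subspace $(f,s)^{-1}(\Sigma)$ contains this germ. Since $\cY$ is smooth and
connected, this subspace is $\cY$.
\end{proof}

\begin{cor}
\label{contet}
Suppose that $\cY$ and $f$ are defined over $K$, and let $\cA\to\cY$ be the
corresponding family. Let $s$ be a global section of the \'etale local system
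$V_p(\cA)^{[n]}$. If $s$ is a Hodge class at one classical point, it is a
Hodge class at all of them.
\end{cor}
\begin{proof}
The local system $V_p(\cA)$ is de Rham, with filtered connection $f^*\cH$,
compatibly with restriction to classical points (\cite{Sc}, Theorem 1.10, and
\cite{LZ}). So $s$ gives a horizontal section of $\Fil^0f^*\cH^{[n]}$. We
apply \ref{contdR} and the second fact of \ref{locus}.
\end{proof}

\section{Criterion in the case of bad reduction}
All our statements are unchanged by isogenies and by finite extensions of
$K$. We may thus assume that $A$ has a principal polarization, a level $n_0$
structure and split semi-stable reduction.

\subsection{Raynaud's $1$-motive}
Let $M=[u\colon Y\to G]$ be the $1$-motive which uniformizes $A$
(\cite{Ray}, 4.2). The group $G$ extends to $\OO_K$, and there is a canonical
isomorphism of Galois representations $V_p(A)=V_p(M)$. A \emph{Hodge class}
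of a $1$-motive is a rational tensor of its mixed Hodge realization
(\cite{De1}, \S10) which lies in $W_0\cap\Fil^0$. By Brylinski (\cite{Br},
2.2.5), these classes are absolute Hodge; in particular they are local Tate
classes.

\begin{lem}
\label{split}
Let $M'=[Y\to G]$ be any $1$-motive over $K$ with these $Y$ and $G$, let
$V=V_p(M')$, and let $s\in V^{[n]}$ be a local Tate class. Then $s\in W_0$,
and there is a $\qp$-linear splitting $\beta\colon\Gr^WV\to V$ of $W$ such
that $\beta(\bar s)=s$. In particular $\bar s=0$ implies $s=0$.
\end{lem}
\begin{proof}
Enlarge $K$ so that $s$ is invariant, and let $p^f$ be the cardinality of the
residue field. The representation $V$ is semi-stable. On
$\Gr^W_iD_{st}(V)$, the eigenvalues of $\Phi^f$ are Weil numbers of weight
$i$. So $W$ has a unique $\Phi$-stable splitting on $D_{st}(V)$. As $s$ is
fixed by $\Phi$, it lies in the summand of weight $0$.

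This proves that $s\in W_0$, and that the $\qp$-scheme of splittings sending
$\bar s$ to $s$ has a point in $B_{st}$. This scheme is then a torsor under a
unipotent group, so it has a rational point.
\end{proof}

\subsection{Integration of the $p$-adic monodromy}
\label{family}
Choose a uniformizer $\varpi$ of $K$. Since
$G(K)/G(\OO_K)=T(K)/T(\OO_K)$, we can write in a unique way
$$u(y)=u_1(y)\cdot N(y)(\varpi),\qquad u_1\colon Y\to G(\OO_K),\quad
N\colon Y\to X_*(T)$$
(\cite{Ray}, 4.5). The polarization makes $N$ a positive definite symmetric
form on $Y$. We also write $N$ for the composite
$$V_p(M)(1)\to Y\otimes\qp(1)\to X_*(T)\otimes\qp(1)\to V_p(M),$$
and we let it act on tensors as a derivation.

Replacing $\varpi$ by a variable $t$ gives a polarized $1$-motive over
$\G_{m,K}$,
$$\cM=[u_t\colon Y\to G],\qquad u_t(y)=u_1(y)\cdot N(y)(t),$$
with $\cM_\varpi=M$. A choice of $p$-power roots of $t$ identifies
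$V_p(\cM_t)$ with $V_p(\cM_1)$. An element $\sigma$ of the fundamental group
then acts by
\begin{equation}
\label{action}
\exp(\kappa_t(\sigma)N)\circ\rho_1(\sigma),
\end{equation}
where $\kappa_t(\sigma)\in\Z_p(1)$ is the Kummer cocycle of $t$ and $\rho_1$
is the Galois representation of $\cM_1$.

The next lemma is a form of \cite{Pa}, 1.3.3. We give a direct proof.

\begin{lem}
\label{killed}
Every local Tate class of $A$ is killed by $N$. If it is fixed by
$\Gal(\qpb/K)$, it extends to a section of $V_p(\cM)^{[n]}$ over $\G_{m,K}$.
\end{lem}
\begin{proof}
Let $V_\varpi$ be the extension of $\qp$ by $\qp(1)$ defined by
$\kappa_\varpi$. Let $\Gamma$ be the Zariski closure of the image of an open
subgroup of $\Gal(\qpb/K)$ acting on
$V_p(\cM_1)\oplus\qp(1)\oplus V_\varpi$. The kernel of the action of $\Gamma$
on the first two summands is a subgroup of $\G_a$. These two summands are
crystalline, because $\cM_1$ extends to $\OO_K$. On the other hand
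$V_\varpi$ is not potentially crystalline, so it is not in the tannakian
category they generate. The kernel is therefore all of $\G_a$. By
\eqref{action} it acts on $V_p(M)$ through the exponential of $N$. This gives
the first assertion. The second follows, since the geometric fundamental
group of $\G_m$ also acts through this exponential.
\end{proof}

Put $R=\OO_K[[t]][1/pt]$. The $1$-motive $\cM$ is a polarized degeneration
datum over $\OO_K[[t]]$ for the ideal $(t)$. Mumford's construction
(\cite{FC}, III, \S\S4--7) attaches to it a principally polarized abelian
scheme $\cA$ over $R$, with isomorphisms $\cA[m]\cong\cM[m]$ for all $m$. We
need two standard properties, both compatible with these isomorphisms.
\begin{enumerate}
\item The construction commutes with the base change $t\mapsto\varpi$, so
that $\cA_\varpi=A$.
\item After the base change $R\to\C((t))$ given by $\iota$, the scheme $\cA$
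is the formal germ of the complex analytic family
$\cA^{an}_t=G(\C)/u_t(Y)$, defined for $0<|t|\ll1$ (see \cite{La}).
\end{enumerate}
Since inertia acts trivially on $A[n_0]$, the map $N$ is divisible by $n_0$.
So $\cM[n_0]$ is constant and the level structure of $A$ extends to $\cA$.
The elements of $R$ are functions on the $p$-adic punctured disc
$\mathbb{D}^*=\{0<|t|_p<1\}$, and we obtain a morphism
$\mathbb{D}^*\to\bA^{an}$ over $K$.

The direct implication of the next theorem can also be extracted from the
description of the toroidal boundary in \cite{MP}.

\begin{theo}
\label{AM}
A local Tate class $s\in V_p(A)^{[n]}=V_p(M)^{[n]}$ is a Hodge class of $A$
if and only if it is a Hodge class of $M$.
\end{theo}
\begin{proof}
We enlarge $K$ so that $s$ is invariant, and then make the above
construction. By \ref{killed}, $s$ extends to a section $t\mapsto s(t)$ over
$\G_{m,K}$, and hence to a section of $V_p(\cA)^{[n]}$ over $\Spec(R)$. Let
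$s_\eta$ be its value at a geometric generic point.

The scheme $\cA$ is defined over a finitely generated, hence countable,
$\Q$-subalgebra $R_0$ of $R$. A nonzero element of $R$ has finitely many
zeros in $\mathbb{D}^*$. So there is a classical point $t_1$ at which
evaluation is injective on $R_0$. The geometric fibre at $t_1$ and the
geometric generic fibre then come from the same abelian variety over an
algebraic closure of the fraction field of $R_0$. Hence $s_\eta$ is a Hodge
class if and only if $s(t_1)$ is one. By \ref{contet}, this holds if and only
if $s=s(\varpi)$ is a Hodge class of $A$.

We argue in the same way over $\C$. By property 2, $\cA_{\C((t))}$ is defined
over a finitely generated ring of convergent series. Evaluation is injective
on this ring at all small $t_2\in\C^*$ outside a countable set. For such a
$t_2$, the class $s_\eta$ is a Hodge class if and only if $s(t_2)$ is a Hodge
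class of $\cA^{an}_{t_2}$.

The abelian variety $G(\C)/u_{t_2}(Y)$ and the $1$-motive $\cM_{t_2}$ have
the same homology lattice and the same Hodge filtration. We also know that
$s(t_2)\in W_0$. So $s(t_2)$ is a Hodge class of $\cA^{an}_{t_2}$ if and only
if it is a Hodge class of $\cM_{t_2}$. Finally, in a flat trivialization the
Hodge filtrations of the $\cM_t$, for $t\in\C^*$, differ by exponentials of
multiples of $N$, and these fix $s$. The last condition is therefore
independent of $t_2\in\C^*$, and we can test it at $\iota(\varpi)$.
\end{proof}

\subsection{Kummer theory and the leading term}
Let $H$ be the graded Hodge structure of $M$, that is
$$H=Y_\Q\oplus\Hun(B,\Q)\oplus X_*(T)_\Q(1).$$
Let $U\subset\GL(H)$ be the group of automorphisms which preserve $W$ and
induce the identity on $\Gr^W$. Its Lie algebra is $\uu_{-1}\oplus\uu_{-2}$,
where
$$\uu_{-1}=\Hun(C,\Q),\quad C=\Hom(Y,B)\times\Hom(X^*(T),B^\vee),$$
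$$\uu_{-2}=\Hun(E,\Q),\quad E=\Hom(Y,T).$$
The subgroup $U_{-2}=\exp(\uu_{-2})$ is central. The map $Y\to B$ and the
extension $G$ define a point $c\in C(K)$. The torus $E$ acts on the
$1$-motives having this point $c$, by multiplying $u$.

We recall how these data appear in the realizations (\cite{De1}, \S10; we fix
the signs in the above identifications accordingly). The mixed Hodge
structure of $M$ is $(H,W,g\Fil)$ for an element $g\in U(\C)$, determined by
its class in
$$U(\Q)\backslash U(\C)/\Fil^0U(\C).$$
We call this class the \emph{period} of $M$. Its image in
$\uu_{-1,\C}/(\uu_{-1}+\Fil^0)=C(\C)\otimes\Q$ is $c$. Likewise a splitting
$\beta$ of $V_p(M)$ gives a cocycle
$\sigma\mapsto\beta^{-1}\sigma\beta\sigma^{-1}$ with values in $U(\qp)$,
whose image in $\mathrm{H}^1(K,V_p(C))$ is the Kummer class of $c$. The
action of $q\in E$ multiplies the period by the element of $U_{-2}(\C)$ given
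by $\log q$, and the cocycle by the Kummer cocycle $\kappa_q$.

We will use twice the following remark. If $J$ is an abelian variety or a
split torus over $K$, the kernel of $J(K)\to\mathrm{H}^1(K,V_p(J))$ is the
torsion subgroup. Indeed, $J(K)$ is a product of copies of $\Z$, copies of
$\Z_p$ and a finite group.

\begin{theo}
\label{leading}
A local Tate class $s$ of $M$ is a Hodge class if and only if its leading
term $\bar s$ is a Hodge class of $H$.
\end{theo}
\begin{proof}
The condition is clearly necessary. Suppose that $\bar s$ is a Hodge class,
and let $U_s\subset U$ be its stabilizer. It is defined over $\Q$. As
$\bar s$ is homogeneous and of type $(0,0)$, the Lie algebra of $U_s$ is a
sum $\mathfrak{c}\oplus\mathfrak{e}$ of Hodge substructures of $\uu_{-1}$ and
$\uu_{-2}$. They correspond to an abelian subvariety $C_s\subset C$ and a
subtorus $E_s\subset E$. If the period of a $1$-motive has a representative
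in $U_s(\C)$, then $\bar s$ is the leading term of one of its Hodge classes.
We will show that this is the case for $M$, enlarging $K$ when needed.

By \ref{split}, the cocycle $z$ of $M$ can be chosen with values in
$U_s(\qp)$. The image of $c$ in $(C/C_s)(K)$ thus has trivial Kummer class,
so it is a torsion point. It follows that the period of $M$ has a
representative in $U_s(\C)U_{-2}(\C)$. Hence $M=q\cdot M'$, where
$q\in E(\C)=E(\qpb)$ and the period of $M'$ has a representative in
$U_s(\C)$. We may assume $q\in E(K)$.

Now $M'$ has a Hodge class with leading term $\bar s$, and this is a local
Tate class. By \ref{split}, the cocycle $z'$ of $M'$ can also be chosen with
values in $U_s(\qp)$. There is then an element $h\in U(\qp)$ such that
\begin{equation}
\label{cocycle}
z(\sigma)=h^{-1}\,z'(\sigma)\,\kappa_q(\sigma)\,\sigma(h)
\qquad\textrm{for all }\sigma\in\Gal(\qpb/K).
\end{equation}
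The image of $h$ in $(\uu_{-1}/\mathfrak{c})\otimes\qp=V_p(C/C_s)$ is Galois
invariant by \eqref{cocycle}. It is zero, because $(C/C_s)(K)$ has finite
torsion. So all the terms of \eqref{cocycle} lie in $U_sU_{-2}$, and we may
project this relation to $U_sU_{-2}/U_s=\uu_{-2}/\mathfrak{e}$. We find that
the image of $q$ in $(E/E_s)(K)$ has trivial Kummer class. It is thus a
torsion point, and the period of $M$ has a representative in $U_s(\C)$.

So $M$ has a Hodge class $s'$ with leading term $\bar s$. The difference
$s-s'$ is a local Tate class with zero leading term. It vanishes by
\ref{split}.
\end{proof}

\subsection{The criterion}
\begin{cor}
\label{criterion}
A local Tate class of $A$ is a Hodge class if and only if all the components
$s_j\in V_p(B)^{[m_j]}$ of its leading term are Hodge classes of $B$.
\end{cor}
\begin{proof}
Combine \ref{AM} and \ref{leading}.
\end{proof}

\section{The part with good reduction}
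Let $B$ be a nonzero polarized abelian variety over $K$ with good reduction.
Let $L$ be the fraction field of $W(\fpb)$, with its Frobenius $\sigma_L$.
Let $D$ be the dual of the first crystalline cohomology group of $B_0$ with
coefficients in $L$. It has a Frobenius $\Phi$ with slopes in $[-1,0]$ and,
after a finite extension of scalars, a filtration with jumps $-1$ and $0$.

We write $S$ for the set of algebraic classes in the spaces $D^{[m]}$ which
lie in $\Fil^0$. By the comparison theorem, $S$ is also the set of local Tate
classes of $B$ which are algebraic on the special fibre. We must show that it
is the set of Hodge classes.

\subsection{Algebraic cycles in characteristic $p$}
Here are the results on cycles that we use.

\begin{theo}[OpenAI, Milne]
\label{inputs}
\leavevmode
\begin{enumerate}
\item[(a)] Every Hodge class on a complex abelian variety with complex
multiplication is algebraic \cite{OA1}.
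\item[(b)] Let $B_0$ be any abelian variety over $\fpb$. The algebraic
classes in $D^{[m]}$ form a $\Q$-structure of the $L$-subspace of classes
fixed by a power of the Frobenius endomorphism.
\item[(c)] If $\psi$ is the form on $D$ given by a polarization and
$s\in D^{[m]}$ is a nonzero algebraic class, then
$\psi^{\otimes2m}(s,s)\neq0$.
\item[(d)] If $B$ is defined over $\qb$, the crystalline specialization of
every Hodge class of $B$ is algebraic \cite{OA2}.
\end{enumerate}
\end{theo}

Milne proved that (a) implies, for abelian varieties over finite fields, the
Tate conjecture \cite{Mi1} and the Hodge standard conjecture \cite{Mi2}.
The Tate conjecture says that the rank of the cycles modulo numerical
equivalence is the dimension of the subspace in (b). The cycle classes
therefore span this subspace, and the intersection pairing on it is perfect.
So crystalline and numerical equivalence agree, which gives (b). Assertion
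(c) is the positivity of the polarization $\psi^{\otimes2m}$ provided by the
Hodge standard conjecture.

\begin{prop}
\label{easy}
Every Hodge class of $B$ belongs to $S$.
\end{prop}
\begin{proof}
After an isogeny, a Hodge class $s$ of $B$ gives a $\qpb$-point of a Hodge
component. Lift it to a resolution of an irreducible component over $\qb$.
The tautological class is horizontal on this resolution. A small $p$-adic
polydisc around our point maps into the residue disc of $B_0$ in $\bA$, so
the crystalline specialization of the class is constant on it. This polydisc
contains $\qb$-points, and we apply \ref{inputs} (d).
\end{proof}

\subsection{The group attached to $S$}
Let $\cG\subset\GL(D)\times\G_m$ be the $L$-group fixing $S$. The
polarization belongs to $S$, so $\cG$ is a subgroup of $\GSp(D)$ and the
second projection is the multiplier.

\begin{lem}
\label{group}
The group $\cG$ is connected and reductive, and the filtration of $D$ is
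split by a cocharacter $\mu$ of $\cG$. There is a $\Q$-torus
$T_0\subset\End^0(B_0)^\times$ such that $T_{0,L}$ is a maximal torus of
$\cG$.
\end{lem}
\begin{proof}
Consider the finite sums of spaces $D^{\otimes i}(j)$, with as morphisms the
algebraic correspondences preserving the filtration. Let $\mathscr{C}$ be the
pseudo-abelian envelope of this category. It is a rigid $\Q$-linear tensor
category with finite dimensional morphism spaces, and it has a faithful
tensor functor to $L$-vector spaces. By \ref{inputs} (c), every nonzero
morphism from the unit object has a retraction. So $\mathscr{C}$ has no
nonzero numerically trivial morphism. By Jannsen's argument (\cite{Ja};
\cite{AK}, 8.2.2), it is abelian and semi-simple. It is thus tannakian, and
its group $\cG$ is reductive. The filtration is a tensor filtration of the
fibre functor, exact by semi-simplicity. So it is split by a cocharacter of
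$\cG$ over a finite extension of $L$.

The group $\cG$ is defined by finitely many cycles. Let $\pi$ be the
Frobenius endomorphism of a model of $B_0$ over a sufficiently large finite
field. Then $\pi\in\cG(L)$. Take an object of $\mathscr{C}$ on which $\cG$
acts through a finite quotient. A power of $\pi$ acts trivially on it, so it
is spanned by algebraic classes by \ref{inputs} (b). The cocharacter $\mu$
also acts trivially, so these classes lie in $\Fil^0$ and are fixed by $\cG$.
Hence $\cG$ has no nontrivial finite quotient, and it is connected.

The $\Q$-group $\End^0(B_0)^\times\times\G_m$ acts on the $\Q$-vector spaces
of algebraic classes. Let $I$ be the subgroup fixing $S$. By \ref{inputs}
(b), $I_L$ is the centralizer in $\cG$ of the semi-simple element $\pi$. It
has the same rank as $\cG$, and we take for $T_0$ a maximal $\Q$-torus of
$I$.
\end{proof}

Let $\mathsf{G}\subset\GSp(V_p(B))$ be the $\qp$-group fixing $S$, viewed as
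a set of local Tate classes. It contains the image of an open subgroup of the
Galois group. The isomorphisms $V_p(B)\otimes L\to D$ respecting $S$ (with a
trivialization of the Tate twist) form a scheme having a point in
$B_{cris}$. It is a torsor under $\cG$, which is trivial by Steinberg's
theorem. We fix an $L$-point of it. Then $\cG=\mathsf{G}_L$ and
$\Phi=b\sigma_L$ with $b\in\mathsf{G}(L)$.

We recall what we need about period domains. Hodge and Newton cocharacters
are normalized so that their weights are the jumps and the slopes.

\begin{theo}
\label{period}
Let $\mathsf{G}$ be a connected reductive group over $\qp$. Let $b$ and
$\Fil$ be the Frobenius and the filtration of a crystalline representation
with values in $\mathsf{G}(\qp)$. Suppose that $\Fil$ has minuscule type
$\mu$, and let $\cF$ be the variety of filtrations of this type.
\begin{enumerate}
\item[(a)] We have $b\in B(\mathsf{G},\mu)$. In particular the dominant
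Newton cocharacter of $b$ is bounded by the Galois average $\mu^\diamond$ of
the dominant representative of $\mu$.
\item[(b)] The admissible locus $\cF^{\adm}$ is open in $\cF^{an}$. Its
points over finite extensions of $L$ are the weakly admissible filtrations.
\item[(c)] The space $\cF^{\adm}$ is geometrically connected.
\end{enumerate}
\end{theo}

For (a), see \cite{RZ}, 1.20 and \cite{RV}, 3.1. For (b), see \cite{CF} and
\cite{CFS}, \S3. Assertion (c) is the main theorem of \cite{GlL}.

\subsection{Construction of a lift with complex multiplication}
\label{cm}
Let $F$ be a totally real field of degree $e$. We give $B'=B\otimes\OO_F$ the
polarization defined by the trace form. Its filtered module is
$D'=D\otimes_\Q F$. Let
$$\mathsf{G}'\subset\Res_{F\otimes\qp/\qp}\mathsf{G},\qquad
T'\subset\Res_{F/\Q}T_0$$
be the subgroups on which the multiplier lies in $\G_m$. The multiplier of
$\mu$ has weight $-1$, and $\mu$ is conjugate to a cocharacter of $T_0$. So
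the multiplier has connected kernel on $\mathsf{G}$ and on $T_0$. It follows
that $\mathsf{G}'$ is connected and reductive, and that $T'$ is a torus.

For $s\in S\cap D^{[m]}$ with $m>0$, put
$$s'=s\otimes\delta\in D^{[m]}\otimes_\Q F^{\otimes2m}=D'^{[m]},$$
where $\delta$ is the idempotent corresponding to the multiplication
$F^{\otimes2m}\to F$. Over an algebraic closure we have $D'=D^{e}$, and $s'$
is the sum of the copies of $s$ in the $e$ summands. Thus $s'$ is an
algebraic class in $\Fil^0$, fixed by $\mathsf{G}'$. We recover $s$ from
$s'$ by a $\Q$-linear form on $F^{\otimes2m}$. So $s$ is a Hodge class of $B$
as soon as $s'$ is a Hodge class of $B'$.

Let $\nu$ be the Newton cocharacter of $D$. It commutes with $T_0$, so it
belongs to $X_*(T_0)_\Q$, and it is defined over $\qp$. Kisin's construction
(\cite{Ki}, \S2.2) requires a cocharacter of $T_0$ conjugate to $\mu$ whose
Galois average is $\nu$. The next lemma provides one for $T'$. Restriction of
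scalars from a totally real field is used for a similar purpose in \cite{KZ}.

\begin{lem}
\label{average}
For a suitable $F$, there is a cocharacter $\mu'$ of $T'$ over $\qpb$ which
is conjugate under $\mathsf{G}'$ to the diagonal image of $\mu$, and whose
average under $\Gal(\qpb/\qp)$ is the diagonal image of $\nu$.
\end{lem}
\begin{proof}
Let $K_1/\qp$ be a finite Galois extension which splits $T_0$, with group
$\Gamma$. Let $\mathcal{W}$ be the Weyl group, and let
$\Omega\subset X_*(T_0)$ be the $\mathcal{W}$-orbit formed by the conjugates
of $\mu$. The embedding $T_{0,L}\to\mathsf{G}_L$ is conjugate by $b$ to its
Frobenius transform. So, for $\gamma\in\Gamma$, the orbit $\gamma\Omega$
corresponds to the transform by $\gamma$ of the conjugacy class of $\mu$.

Choose a closed Weyl chamber containing $\nu$, and let $\mu_\gamma$ be the
dominant element of $\gamma\Omega$. Then $\mu^\diamond$ is the average of the
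$\mu_\gamma$. By \ref{period} (a), $\nu$ lies in the convex hull of
$\mathcal{W}\mu^\diamond$. This is a rational polytope, so there are
$w_1,\dots,w_r\in\mathcal{W}$ such that
$$\nu=\frac1{r|\Gamma|}\sum_{i=1}^r\sum_{\gamma\in\Gamma}w_i\mu_\gamma,
\qquad w_i\mu_\gamma\in\gamma\Omega.$$
Let $K_2$ be the unramified extension of degree $r$ of $K_1$. It is Galois
over $\qp$, with group $\Gamma_2$ of order $e=r|\Gamma|$. We assign the $r$
cocharacters $w_i\mu_\gamma$ to the $r$ lifts of $\gamma$. This gives
elements $\omega_\tau\in\tau\Omega$, for $\tau\in\Gamma_2$, whose sum is
$e\nu$.

By weak approximation and Krasner's lemma, there is a totally real field $F$
with $F\otimes\qp=K_2$. A cocharacter of $\Res_{F/\Q}T_0$ is then a function
$\mu'\colon\Gamma_2\to X_*(T_0)$, with Galois action
$(\tau\mu')(x)=\tau\mu'(\tau^{-1}x)$. We define
$$\mu'(\tau^{-1})=\tau^{-1}\omega_\tau.$$
All the values of $\mu'$ lie in $\Omega$. So $\mu'$ is a cocharacter of $T'$,
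conjugate to the diagonal image of $\mu$ under the derived group of
$\mathsf{G}'$. Its average is Galois invariant and has the value
$e^{-1}\sum_\tau\omega_\tau=\nu$ at $1$. Since $\nu$ is invariant, this
average is the constant function $\nu$.
\end{proof}

We fix $F$ and $\mu'$ as in the lemma.

\begin{prop}
\label{lift}
There is an abelian variety $Z$ over $\qb$ with complex multiplication, and a
quasi-isogeny between its special fibre and $B'_0$, such that the Hodge
filtration of $Z$ is the filtration of $D'$ defined by $\mu'$. For every
$s\in S$, the class $s'$ is a Hodge class of $Z$.
\end{prop}
\begin{proof}
Let $T''\supset T'$ be a maximal $\Q$-torus of the group of quasi-isogenies
of $B'_0$ preserving the polarization up to a scalar. As in \ref{group},
$T''_L$ is a maximal torus of $\GSp(D')$. Its weights on $D'$ are distinct,
and the Rosati involution permutes them without fixed point. This involution
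is positive. So $T''(\Q)$ generates a CM algebra
$\mathsf{E}\subset\End^0(B'_0)$ of degree $2\dim B'$. The weights on which
$\mu'$ takes the value $-1$ form a CM type of $\mathsf{E}$.

Let $Z$ be an abelian variety of this type, and let $Z_0$ be its special
fibre. By the Shimura-Taniyama formula, the Newton cocharacter of $Z_0$ is
the Galois average of $\mu'$, which is the Newton cocharacter of $B'_0$. Over
a large finite field, the Frobenius endomorphisms of $Z_0$ and $B'_0$ are
thus Weil numbers in $\mathsf{E}$ with the same valuations at all places.
Their quotient is a root of unity. By Tate's theorem, $Z_0$ and $B'_0$ are
$\mathsf{E}$-linearly isogenous over $\fpb$ (compare \cite{Ta}). The Hodge
filtration of $Z$ is determined by the CM type, so it is the one defined by
$\mu'$.

The Mumford-Tate group of $Z$ is the smallest $\Q$-subtorus of
$\Res_{\mathsf{E}/\Q}\G_m$ containing $\mu'$. It is contained in $T'$, so it
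fixes $s'$. Hence $s'$ is a linear combination of Hodge classes of $Z$, with
coefficients in a finite extension of $L$. These classes are algebraic by
\ref{inputs} (a), so they specialize to algebraic classes of $Z_0$. The class
$s'$ is algebraic too. By \ref{inputs} (b), the coefficients can be taken in
$\Q$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{theo}
\label{good}
The set $S$ is the set of Hodge classes of $B$.
\end{theo}
\begin{proof}
By \ref{easy} and \ref{cm}, it remains to show that $s'$ is a Hodge class of
$B'$ for $s\in S$. After an isogeny, we may assume that $B'$ is principally
polarized. We work with adic spaces over $\C_p$.

Let $\cF$ be the variety of filtrations of $D'$ conjugate under
$\mathsf{G}'$ to that of $B'$. The class $s'$ lies in $\Fil^0$ at every point
of $\cF$. By \ref{average}, \ref{lift} and \ref{period} (b), the filtrations
of $B'$ and $Z$ are two points $x_{B'}$ and $x_Z$ of $\cF^{\adm}$.

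Let $\mathcal{R}$ be the generic fibre of the Rapoport-Zink space of the
polarized $p$-divisible group of $B'_0$. It has a uniformization map
$f\colon\mathcal{R}\to\bA^{an}$, with a horizontal trivialization of
$f^*\cH$ by $D'$. It also has an \'etale period map to the Lagrangian
Grassmannian of $D'$ (\cite{RZ}, Chapters 5 and 6). The image of the period
map is the admissible locus for $\GSp$ (see \cite{SW}, \S6), which contains
$\cF^{\adm}$. So the inverse image $\cY$ of $\cF^{\adm}$ in $\mathcal{R}$ is
smooth, and $\cY\to\cF^{\adm}$ is \'etale and surjective. On $\cY$, the class
$s'$ is a horizontal section lying in $\Fil^0$.

By \ref{contdR}, on each connected component of $\cY$ the class $s'$ is a
Hodge class either at all $\C_p$-points or at none. Let
$O_1,O_2\subset\cF^{\adm}$ be the images of the components of these two
kinds. They are open and cover $\cF^{\adm}$.

Two lifts of the isogeny class of $B'_0$ with the same filtration are
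quasi-isogenous by a map inducing the identity of $D'$. This follows from the
theorems of Grothendieck-Messing and Serre-Tate. So the property of $s'$ to
be a Hodge class depends only on the period. If $O_1\cap O_2$ were not empty,
it would contain a $\C_p$-point with a lift to a component of each kind,
which is impossible. The same remark and \ref{lift} give $x_Z\in O_1$. By
\ref{period} (c), we have $O_1=\cF^{\adm}$, and so $x_{B'}\in O_1$.
\end{proof}

We can now prove Theorem \ref{main}. Every Hodge class of $A$ is a local Tate
class. By \ref{criterion}, a local Tate class is a Hodge class if and only if
the components $s_j$ of its leading term are Hodge classes of $B$. By
\ref{good}, this holds if and only if they are algebraic on $B_0$; for
$m_j=0$, both conditions say $s_j\in\Q$. \hfill$\Box$

\section{Applications}
\subsection{General results}
Theorem \ref{main} gives a description of the Mumford-Tate group which does
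not use the complex numbers.

\begin{cor}
\label{mtlocal}
Let $A$ be an abelian variety over a finite extension of $\qp$. Then
$\MT(A)_\qp$ is the subgroup of $\GL(V_p(A))\times\G_m$ fixing the local Tate
classes which are algebraic on the special fibre.
\end{cor}

The group $\mathrm{H}^{2n}(A_\qpb,\qp(n))$ is a direct summand of
$V_p(A^\vee)^{[n]}$. We thus get the following form of the semi-stable
variational Hodge conjecture.

\begin{cor}
Suppose that the Hodge conjecture holds for $A_\C$, for instance that
$\dim A\leq4$ \cite{Ma}. Then a class in $\mathrm{H}^{2n}(A_\qpb,\qp(n))$ is
the class of a cycle on $A_\qpb$ with rational coefficients if and only if it
is a local Tate class and is algebraic on the special fibre.
\end{cor}

The family of \ref{family} gives a short proof of the theorem of \cite{Le}
and \cite{MP}. It uses only \ref{contdR} and \ref{killed}.

\begin{cor}[Morita's conjecture]
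If $A$ does not have potentially good reduction, then $\MT(A)(\Q)$ contains a
unipotent element other than $1$.
\end{cor}
\begin{proof}
Choose finitely many Hodge classes whose stabilizer is $\MT(A)$. By
\ref{killed} they extend over $\mathbb{D}^*$. By \ref{contdR} and the proof
of \ref{contet}, $\mathbb{D}^*$ maps into their Hodge component $\Sigma$. So
$\Spec(R)$ maps into the closed image of $\Sigma$ in $\bA$. This image is not
complete, because $\cA$ degenerates at $t=0$. It is the union of the
conjugates of the image of a component of a Shimura variety for $\MT(A)$.
This Shimura variety is therefore not compact. We conclude by the compactness
criterion of Borel and Harish-Chandra, in the form given in \cite{Pa}, 3.1.5.
\end{proof}

We come back to number fields. There, a Tate class is a tensor fixed by an
open subgroup of the global Galois group.

\begin{cor}
\label{global}
Let $A$ be an abelian variety over a number field, and let $v$ be any finite
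place, of residue characteristic $p$. The following are equivalent:
\begin{enumerate}
\item the Mumford-Tate conjecture holds for $A$ at every prime $\ell$;
\item for every $n$, each Tate class in $V_p(A)^{[n]}$ is a $\qp$-linear
combination of local Tate classes at $v$ which are algebraic on the special
fibre.
\end{enumerate}
\end{cor}
\begin{proof}
By Theorem \ref{main}, the second condition says that the $p$-adic Tate
classes are spanned by Hodge classes. The connected algebraic envelope of the
global Galois image is reductive \cite{Fa} and contained in $\MT(A)_\qp$. So
the condition is equivalent to the equality of these two groups. This
equality holds for one prime if and only if it holds for all primes
(\cite{LP}, 4.3).
\end{proof}

\subsection{Explicit examples}
Let $p$ be odd, and let $a$ be a symmetric $g\times g$ matrix with entries in
$\Z_p$. The periods
$$q_{ij}=p^{\delta_{ij}}(1+p)^{a_{ij}}$$
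define a totally degenerate abelian variety $A$ over $\qp$. We view
symmetric matrices as maps $Y\to X_*(T)$, and hence as nilpotent operators on
$\Gr^WV_p(A)$. The algebraic envelope of the Galois image is the semi-direct
product of $\G_m$ and the unipotent group generated by the matrices $1$ and
$a$. Its dimension is at most $3$. The local Tate classes are the tensors of
weight $0$ killed by $1$ and $a$.

Write $a=\theta_1a_1+\dots+\theta_ra_r$, where the $a_k$ are rational
symmetric matrices and the $\theta_k\in\qp$ are linearly independent over
$\Q$. Theorem \ref{main} says that the Hodge classes are the rational tensors
of weight $0$ killed by $1,a_1,\dots,a_r$. By the representation theory of
$\mathfrak{sl}_2$, they are also killed by the identity matrix viewed as a
map $X_*(T)\to Y$.

\begin{exm}
Suppose that $g\geq2$ and that the $a_k$ span all symmetric matrices. The
above operators generate $\mathfrak{sp}_{2g}$, so $\MT(A)=\GSp_{2g}$. Yet the
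matrix $a$, acting on both $Y$ and $X_*(T)$, defines a nonscalar endomorphism
of the Galois representation. This is the phenomenon found in \cite{GrL}. It
shows that the coefficients of the cycles in Theorem \ref{main} cannot be
taken in $\qp$.
\end{exm}

\begin{exm}
Suppose that the $a_k$ are pairwise anticommuting involutions. The above
operators then generate a Lie algebra $\mathfrak{so}(2,r+1)$ acting through
spin representations, and the Hodge classes are its invariants. The
Mumford-Tate group is of orthogonal type, of arbitrarily large rank, while
the Galois image still has dimension at most $3$.
\end{exm}

\end{document}
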